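\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\fkn}{\mathfrak{n}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dl}{\mathrm{dl}}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}

\makeatletter
\renewcommand{\@makefnmark}{\mbox{\textsuperscript{}}}
\makeatother

\begin{document}
\title{Derived length bounds from conjugacy class sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
The derived length of a finite solvable group is bounded in terms of the number of its character degrees, and it has long been asked whether conjugacy class sizes can take the place of degrees. This paper shows that they can. A finite nonabelian nilpotent group with $m$ class sizes has derived length at most $2m-2$, and a finite solvable group with $m$ class sizes has derived length at most $2m+O(\log m)$. The same bounds hold for the orbit sizes of unipotent and of solvable linear groups over finite fields, and for orbit sizes we show that linear growth is the correct order.
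\end{abstract}

\section{Introduction\protect\footnote{MSC 2020: 20E45, 20D15 (20D10, 20F14)}\protect\footnote{Keywords: conjugacy class sizes, derived length, finite $p$-group, algebra group, orbit sizes}}

Let $G$ be a finite solvable group with derived length $\dl(G)$, and let $\cs(G)$ be the set of sizes of its conjugacy classes. An argument of Taketa \cite{Ta30} shows that if $G$ is nilpotent, then $\dl(G)$ is at most the number of its irreducible character degrees, and Gluck \cite{Gl85} proved that twice this number suffices in general. The companion question, whether $\dl(G)$ is bounded by any function of $|\cs(G)|$, is discussed by Keller \cite{Ke06} and in the survey \cite{CC11}.

It\^o \cite{It53} showed that a group with two class sizes is nilpotent, and Ishikawa \cite{Ish02} showed that it has class at most three. Mann \cite{Ma06} and Isaacs \cite{Is08} extended Ishikawa's theorem to results on the subgroup generated by the smallest noncentral classes. In the other direction, Keller \cite{Ke06} gave a logarithmic bound for $\dl(G/F(G))$, where $F(G)$ is the Fitting subgroup. To our knowledge the problem has remained open for $F(G)$ itself, and in particular for $p$-groups.

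The present paper supplies the missing bound. If $G$ is any finite nonabelian group and $m=|\cs(G)|$, then
\begin{equation}\label{FittingBound}
\dl(F(G))\leq 2m-2.
\end{equation}
Together with Keller's theorem, this gives absolute constants $C_1$ and $C_2$ such that
\begin{equation}\label{SolvableBound}
\dl(G)\leq 2m+C_1\log m+C_2\qquad\text{for every finite solvable group $G$.}
\end{equation}
The precise statements are Theorem \ref{MainTheorem} and Corollary \ref{SolvableGroups}. The inequality (\ref{SolvableBound}) also holds when $m$ is the number of orbit sizes of $G$ on a faithful finite module, with no assumption of coprimality or complete reducibility (Corollary \ref{LinearGroups}).

The approach has a parallel in the work of Diaconis and Thiem on pattern groups \cite{DT09}. In place of conjugation they work with multiplication on either side. A one-sided orbit is a coset of the image of a linear map, so its size is read off from a rank. When the term coupling the two sides vanishes, this linear algebra computes the conjugacy classes themselves. An arbitrary $p$-group has no such multiplication, but it does have pairs of normal subgroups for which the corresponding term vanishes, and Isaacs' lemma in \cite{Is08} compares class sizes across such a pair. Our contribution is a way to link these pairs into a chain whose length is about half the derived length.

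Section 2 reviews orbits of algebra groups, commutator identities and Keller's theorem. Section 3 defines the chains and shows how to lengthen them. Section 4 proves (\ref{FittingBound}) and (\ref{SolvableBound}).

Section 5 builds, from the unitriangular groups, $p$-groups of derived length at least $d$ that act faithfully on a vector space with at most $5d+1$ orbit sizes. Thus, for orbit sizes our bound is sharp up to a constant factor, in contrast with the logarithmic bound for irreducible modules.

\section{Background}

This section describes an analogue of our argument and collects the results that we quote. All groups are finite, and the trivial group has derived length $0$.

\subsection{Algebra groups and their orbits}\label{SectionAlgebraGroups}

For a finite dimensional nilpotent $\FF_q$-algebra $\fkn$, the set $1+\fkn$ is a group under multiplication, called an \emph{algebra group} \cite{DI08}. It is a \emph{pattern group} if $\fkn$ is spanned by strictly uppertriangular matrix units. The basic example is the group $U_n(\FF_q)$ of all unipotent uppertriangular matrices.

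The group $1+\fkn$ acts on both sides of $\fkn$, by
\begin{equation}\label{TwoSided}
(1+A)X(1+B)=X+AX+XB+AXB.
\end{equation}
The left orbit of $X$ is the coset $X+\fkn X$, and its size is $q$ raised to the rank of $A\mapsto AX$ \cite[Section 4.1]{DT09}. For pattern groups in which the last term of (\ref{TwoSided}) is always zero, the two-sided orbits give the conjugacy classes \cite[Section 5.2]{DT09}.

For left orbits our problem has a quick solution. If $0\neq Y\in \fkn X$, then $\fkn Y\subseteq \fkn X$, and $Y\notin\fkn Y$ by nilpotence. So $Y$ has a strictly smaller orbit than $X$. If there are only $m$ left orbit sizes, it follows that $\fkn^{m+1}=0$, and this bounds the derived length of $1+\fkn$. Section 3 carries out a descent of this kind for conjugation.

\subsection{Commutators}

Write $x^g=g^{-1}xg$ and $[x,g]=x^{-1}x^g$. Longer commutators, of elements or of subgroups, are bracketed from the left, and $N=N^{(0)}\supseteq N^{(1)}\supseteq\cdots$ is the derived series of $N$. The counterpart of (\ref{TwoSided}) is
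\begin{equation}\label{CrossTerm}
x^{gh}=x\,[x,h]\,[x,g]\,[x,g,h].
\end{equation}
Normal subgroups $A$, $B$, $C$ of a group satisfy
\begin{align}
[AB,C]&=[A,C]\,[B,C],\label{Additive}\\
[A,B,C]&\subseteq [A,C,B]\,[A,[B,C]],\label{Jacobi}\\
[A,[B,B]]&\subseteq [A,B,B],\label{Square}
\end{align}
where the last two relations are cases of the three subgroups lemma.

If $K_0,\ldots,K_r$ are normal subgroups, then
\begin{equation}\label{Generators}
[K_0,\ldots,K_r]=\langle [x_0,\ldots,x_r]\ \mid\ x_i\in K_i\rangle.
\end{equation}
Indeed, the right side is normal, and modulo it $K_r$ commutes with every $[x_0,\ldots,x_{r-1}]$. Now use induction on $r$.

For a normal subgroup $W$ of $G$, let
$$\cs_G(W)=\{|x^G|\ \mid\ x\in W\}\subseteq \cs(G).$$
This set always contains $1$.

\subsection{Keller's theorem}

The following result is the orbit theorem of \cite{Ke06}. It is needed only to pass from nilpotent groups to solvable groups. The \emph{$p'$-part} of a positive integer is its largest divisor prime to $p$.

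\begin{theorem}[Keller]\label{KellerTheorem}
There are absolute constants $C_1,C_2\geq 0$ with the following property. Let $G$ be a solvable group and let $X$ be a finite faithful irreducible $G$-module of characteristic $p$. If the $p'$-parts of the orbit sizes of $G$ on $X$ take at most $m$ values, then $\dl(G)\leq C_1\log m+C_2$.
\end{theorem}

Keller deduces from this his bound for $\dl(G/F(G))$. We repeat the deduction in the form that we will use.

\begin{corollary}\label{KellerCorollary}
Let $W$ be a nilpotent normal subgroup of a solvable group $G$, with $|\cs_G(W)|\leq m$. Let $N$ be the intersection of the centralizers of the chief factors of $G$ below $W$. Then $\dl(G/N)\leq C_1\log m+C_2$.
\end{corollary}
\begin{proof}
It is enough to bound $\dl(G/C_G(X))$ for each such chief factor $X$. Since $W$ is nilpotent, we may take $X=A/B$, where $B\subseteq A\subseteq W$ are normal $p$-subgroups of $G$. Let $H$ be the stabilizer in $G$ of $xB\in X$, and let $R$ be a Hall $p'$-subgroup of $H$. By coprime action, $R$ centralizes some $y\in xB$. Then $R\subseteq C_G(y)\subseteq H$, so $|G:H|$ and $|y^G|$ have the same $p'$-part. Thus, Theorem \ref{KellerTheorem} applies to $G/C_G(X)$.
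\end{proof}

\section{Flat chains}

This section shows that a large derived length forces a long sequence of commutators with decreasing class sizes. Throughout, $G$ is a group and $N$ is a fixed nilpotent normal subgroup of $G$.

\subsection{Orbits that are cosets}

When the last factor of (\ref{CrossTerm}) is trivial, orbits behave like the left orbits of Section \ref{SectionAlgebraGroups}. For abelian $K$, part (b) of the next lemma is due to Isaacs \cite{Is08}, and the proof below is his. Yadav \cite{Ya13} has also extended it to nonabelian subgroups.

\begin{lemma}[Descent]\label{Descent}
Let $W$ and $K$ be normal subgroups of $G$ with $[W,K,K]=1$. Let $x\in W$ and $S=\{[x,k]\ \mid\ k\in K\}$. Then
\begin{enumerate}
\item[(a)] $S$ is a subgroup, and the $K$-orbit of $x$ is the coset $xS$,
\item[(b)] every $y\in S$ with $y\neq 1$ satisfies $|y^G|<|x^G|$.
\end{enumerate}
\end{lemma}
\begin{proof}
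(a) The group $[W,K]$ lies in the center of $K$. By (\ref{CrossTerm}), the map $k\mapsto [x,k]$ is therefore a homomorphism on $K$. Its image is $S$, and $x^k=x[x,k]$.

(b) Let $H=C_G(x)K$. By (a),
$$|H:C_G(x)|=|K:C_K(x)|=|S|.$$
The group $C_G(x)$ normalizes $S$ and $K$ centralizes $S$, so $y^H\subseteq S\setminus\{1\}$. Thus,
$$|y^G|\leq |G:H|\,|y^H|<|G:H|\,|S|=|x^G|,$$
as claimed.
\end{proof}

A \emph{chain of length $r\geq 0$} is a sequence $\kappa=(K_0,K_1,\ldots,K_r)$ of normal subgroups of $G$ contained in $N$. No inclusions among the $K_i$ are assumed. Write
$$[\kappa]=[K_0,K_1,\ldots,K_r],$$
with $[\kappa]=K_0$ if $r=0$. The chain is \emph{flat} if
\begin{equation}\label{Flat}
[K_0,\ldots,K_{i-1},K_i,K_i]=1\qquad\text{for $1\leq i\leq r$.}
\end{equation}
For chains of the same length, write $\kappa'\leq\kappa$ if $K_i'\subseteq K_i$ for all $i$. Note that each of the conditions in (\ref{Flat}) passes from $\kappa$ to any $\kappa'\leq\kappa$.

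\begin{proposition}\label{ManySizes}
Let $\kappa=(K_0,\ldots,K_r)$ be a flat chain such that $N$ does not centralize $[\kappa]$. Then $|\cs_G(K_0)|\geq r+2$.
\end{proposition}
\begin{proof}
By (\ref{Generators}), there are $x_i\in K_i$ such that $[x_0,\ldots,x_r]$ is not central in $G$. Let $y_0=x_0$ and $y_i=[y_{i-1},x_i]$. All the $y_i$ lie in $K_0$, and they are nontrivial because $y_r$ is. For $1\leq i\leq r$, apply Lemma \ref{Descent} with $W=[K_0,\ldots,K_{i-1}]$, $K=K_i$ and $x=y_{i-1}$. This gives
$$|y_0^G|>|y_1^G|>\cdots>|y_r^G|>1,$$
which are $r+2$ elements of $\cs_G(K_0)$.
\end{proof}

\subsection{Lengthening a flat chain}

For a normal subgroup $W$ of $G$, define the \emph{depth} of $W$ to be
$$\delta(W)=\min\{a\geq 0\ \mid\ [W,N^{(a)}]=1\}=\dl(N/C_N(W)).$$
By (\ref{Additive}), the depth of a product of normal subgroups is the largest of their depths.

\begin{lemma}\label{DepthLemma}
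Let $W$ be a normal subgroup of $G$, and let $a\geq 0$.
\begin{enumerate}
\item[(a)] If $\delta([W,N^{(a)}])\leq a$, then $\delta(W)\leq a+1$.
\item[(b)] $\delta(W)\leq \delta([W,N])+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By (\ref{Square}), $[W,N^{(a+1)}]\subseteq [W,N^{(a)},N^{(a)}]=1$. (b) Apply (a) with $a=\delta([W,N])$, using $[W,N^{(a)}]\subseteq [W,N]$.
\end{proof}

The next lemma is the main point. It says that by shrinking the terms of a chain we can lower its depth to any prescribed positive value. All the terms must be allowed to shrink, including those chosen at earlier stages.

\begin{lemma}[Shrinking]\label{Shrinking}
Let $\kappa$ be a chain with $\delta([\kappa])\geq a\geq 1$. Then there is a chain $\kappa'\leq\kappa$ with $\delta([\kappa'])=a$.
\end{lemma}
\begin{proof}
Among the chains $\kappa'=(L_0,\ldots,L_r)\leq\kappa$ with $\delta([\kappa'])\geq a$, choose one for which $|L_0|\cdots|L_r|$ is least. Since $a\geq 1$, we have $[\kappa']\neq 1$, so every $L_i$ is nontrivial. Since $N$ is nilpotent, $[L_i,N]$ is a proper subgroup of $L_i$, and it is normal in $G$.

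Let $\kappa_i$ be the chain obtained from $\kappa'$ by replacing $L_i$ with $[L_i,N]$. By minimality,
$$\delta([\kappa_i])\leq a-1\qquad\text{for $0\leq i\leq r$.}$$
We claim that
\begin{equation}\label{Leibniz}
[[\kappa'],N]\subseteq [\kappa_0][\kappa_1]\cdots[\kappa_r].
\end{equation}
This inclusion holds for any chain, by induction on its length. It is an equality for $r=0$. For $r\geq 1$, let $A=[L_0,\ldots,L_{r-1}]$. By (\ref{Jacobi}),
$$[A,L_r,N]\subseteq [[A,N],L_r]\,[A,[L_r,N]].$$
The second factor is $[\kappa_r]$. The first lies in $[\kappa_0]\cdots[\kappa_{r-1}]$ by induction and (\ref{Additive}).

By (\ref{Leibniz}), $\delta([[\kappa'],N])\leq a-1$. Lemma \ref{DepthLemma} (b) now gives $\delta([\kappa'])\leq a$.
\end{proof}

\begin{proposition}\label{Lengthening}
Let $\kappa=(K_0,\ldots,K_r)$ be a flat chain with $\delta([\kappa])\geq a+2$, where $a\geq 1$. Then there is a flat chain $\kappa'=(K_0',\ldots,K_{r+1}')$ with $K_0'\subseteq K_0$ and $\delta([\kappa'])=a$.
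\end{proposition}
\begin{proof}
By Lemma \ref{DepthLemma} (a), $\delta([[\kappa],N^{(a)}])>a$. Lemma \ref{Shrinking} therefore gives a chain
$$\kappa'\leq (K_0,\ldots,K_r,N^{(a)})\qquad\text{with}\qquad \delta([\kappa'])=a.$$
For $i\leq r$, the chain $\kappa'$ inherits condition (\ref{Flat}) from $\kappa$. For $i=r+1$, we have
$$[[\kappa'],K'_{r+1}]\subseteq [[\kappa'],N^{(a)}]=1,$$
because $[\kappa']$ has depth $a$.
\end{proof}

\begin{corollary}\label{Counting}
Let $\kappa=(K_0,\ldots,K_r)$ be a flat chain with $\delta([\kappa])\geq 2s-1$, where $s\geq 1$. Then $|\cs_G(K_0)|\geq r+s+1$.
\end{corollary}
\begin{proof}
For $s=1$ this is Proposition \ref{ManySizes}. For $s\geq 2$, apply Proposition \ref{Lengthening} with $a=2s-3$. By induction on $s$,
$$|\cs_G(K_0)|\geq |\cs_G(K_0')|\geq (r+1)+(s-1)+1,$$
as claimed.
\end{proof}

\section{A bound for the derived length}

This section proves the main theorem and its consequences for solvable groups and linear groups. Two examples follow.

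\begin{theorem}\label{MainTheorem}
Let $N$ be a nilpotent normal subgroup of a finite group $G$.
\begin{enumerate}
\item[(a)] If $W\subseteq N$ is normal in $G$, then $\dl(N/C_N(W))\leq 2|\cs_G(W)|-2$.
\item[(b)] If $N$ is nonabelian, then $\dl(N)\leq 2|\cs_G(N)|-2$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) Let $m=|\cs_G(W)|$. The chain $(W)$ has length $0$ and is flat. If $\delta(W)\geq 2m-1$, then Corollary \ref{Counting} with $r=0$ and $s=m$ gives $m\geq m+1$, which is impossible.

(b) Let $m=|\cs_G(N)|$, so that $m\geq 2$, and let $a=2m-3\geq 1$. Suppose that $\dl(N)\geq 2m-1=a+2$. Then $N^{(a)}$ is nonabelian, so $\delta(N^{(a)})\geq a+1$. By Lemma \ref{DepthLemma} (b), $\delta([N,N^{(a)}])\geq a$. Lemma \ref{Shrinking} gives a chain
$$\kappa=(K_0,K_1)\leq (N,N^{(a)})\qquad\text{with}\qquad \delta([\kappa])=a.$$
This chain is flat, since $K_1\subseteq N^{(a)}$ and $N^{(a)}$ centralizes $[\kappa]$. Corollary \ref{Counting} with $r=1$ and $s=m-1$ now gives $m\geq |\cs_G(K_0)|\geq m+1$, again a contradiction.
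\end{proof}

\begin{corollary}\label{SolvableGroups}
Let $G$ be a finite group with $m$ conjugacy class sizes.
\begin{enumerate}
\item[(a)] If $G$ is nonabelian, then $\dl(F(G))\leq 2m-2$. In particular, a nonabelian nilpotent group satisfies $\dl(G)\leq 2m-2$.
\item[(b)] If $G$ is solvable, then $\dl(G)\leq 2m+C_1\log m+C_2$.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) Since $m\geq 2$, this is clear if $F(G)$ is abelian. Otherwise, apply Theorem \ref{MainTheorem} (b).

(b) We may assume that $G$ is nonabelian. By Gasch\"utz's theorem, $F(G)/\Phi(G)$ is a faithful completely reducible module for $G/F(G)$ (see \cite[III.4]{Hu67}). Hence $F(G)$ is the intersection of the centralizers of the chief factors below $F(G)$. Corollary \ref{KellerCorollary} gives $\dl(G/F(G))\leq C_1\log m+C_2$, and we add to this the bound in (a).
\end{proof}

\begin{corollary}\label{LinearGroups}
Let $G$ act faithfully by automorphisms on a finite abelian group $V$, with $m$ orbit sizes.
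\begin{enumerate}
\item[(a)] If $G$ and $V$ are $p$-groups, then $\dl(G)\leq 2m-2$.
\item[(b)] If $G$ is solvable, then $\dl(G)\leq 2m+C_1\log m+C_2$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $\Gamma=V\rtimes G$. The $\Gamma$-classes in $V$ are the $G$-orbits, so $|\cs_\Gamma(V)|=m$. For (a), apply Theorem \ref{MainTheorem} (a) to $\Gamma$, with $N=\Gamma$ and $W=V$.

For (b), let $M$ be the set of elements of $G$ that act trivially on every composition factor of $V$. As a group of automorphisms stabilizing a series, $M$ is nilpotent. Since $V$ lies in the hypercenter of $N=V\rtimes M$, the normal subgroup $N$ of $\Gamma$ is also nilpotent. Theorem \ref{MainTheorem} (a) gives $\dl(M)\leq 2m-2$, and Corollary \ref{KellerCorollary} gives $\dl(G/M)=\dl(\Gamma/N)\leq C_1\log m+C_2$.
\end{proof}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item For $m=2$, Corollary \ref{SolvableGroups} (a) says that a $p$-group with two class sizes is metabelian, in agreement with \cite{Ish02}. For three class sizes it gives derived length at most $4$.
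\item Derived length cannot be replaced by nilpotency class. The dihedral group of order $2^n$, for $n\geq 4$, has three class sizes and class $n-1$.
\end{enumerate}

\subsection{Examples}

\subsubsection*{Example 1: $U_n(\FF_q)$.}

Let $G=N=U_n(\FF_q)$. Its lower central series consists of the pattern groups
\begin{equation}\label{LowerCentral}
G_k=\{x\in G\ \mid\ x_{ij}=0\text{ for $0<j-i<k$}\},\qquad\text{with}\qquad [G_k,G_l]=G_{k+l}.
\end{equation}
Thus, $G^{(a)}=G_{2^a}$ and $\dl(G)=\lceil\log_2 n\rceil$. For $n=2^d+1$ with $d\geq 2$, the chain
$$(G_1,\ G_{2^{d-1}},\ G_{2^{d-2}},\ \ldots,\ G_2)$$
is flat. In Proposition \ref{ManySizes} we may take $y_i$ to be the transvection with a one in position $(1,n+1-2^{d-i})$. Its class is obtained by filling in the rest of the first row to the right of this position, so
$$|y_i^G|=q^{2^{d-i}-1}\qquad\text{for $0\leq i\leq d-1$.}$$

\subsubsection*{Example 2: Two orbit sizes.}

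Let $p$ be odd, and let $G$ consist of the maps of $\FF_p^4$ given by
$$(v_1,v_2,v_3,v_4)\mapsto \Bigl(v_1+av_2+\tbinom{a}{2}v_3,\ v_2+av_3,\ v_3,\ v_4+bv_2+cv_3\Bigr),\qquad a,b,c\in\FF_p.$$
This is a nonabelian group of order $p^3$. A vector is fixed if $v_2=v_3=0$, and otherwise its orbit has size $p^2$. Thus, equality holds in Corollary \ref{LinearGroups} (a) for $m=2$.

\section{Linear groups with few orbit sizes}

This section shows that the linear term in Corollary \ref{LinearGroups} is necessary.

\begin{theorem}\label{Sharpness}
Let $d\geq 1$ and let $p>2^{d-1}$ be prime. There are a finite $\FF_p$-vector space $V$ and a $p$-group $H\subseteq\GL(V)$ such that $\dl(H)\geq d$ and $H$ has at most $5d+1$ orbit sizes on $V$.
\end{theorem}

Fix $n=2^d$ and $G=U_n(\FF_p)$, so that $\dl(G)=d$. The natural module $\FF_p^n$ has $n$ orbit sizes. We will enlarge both the group and the module so as to make most of the orbit sizes equal.

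All modules below are finite $\FF_pG$-modules, and $\Hom$ denotes $\FF_p$-linear maps, with the usual action of $G$. Let $I$ be the augmentation ideal of $\FF_pG$, and let $G_k$ be as in (\ref{LowerCentral}). We use two standard facts:
\begin{align}
&g\in G_k\quad\text{implies}\quad g-1\in I^k,\label{DimensionSubgroup}\\
&I^aA=0\text{ and }I^bB=0\quad\text{imply}\quad I^{a+b}\,\Hom(A,B)=0.\label{HomLength}
\end{align}
The first holds for the lower central series of any group. The second follows by taking the tensor product of filtrations of $A^*$ and $B$ with trivial factors.

\subsection{Covers}

A \emph{cover} of a module $W$ is a $p$-group $H\subseteq \GL(V)$, where $V$ is a finite $\FF_p$-vector space, together with a linear surjection $\rho:V\rightarrow W$ such that
\begin{enumerate}
\item[(1)] $\ker(\rho)$ is stable under $H$,
\item[(2)] $H$ and $G$ induce the same subgroup of $\GL(W)$.
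\end{enumerate}
Let $\mu(W)$ be the least number of orbit sizes of $H$ on $V$, taken over all covers of $W$. If $W$ is a quotient of a module $P$, then a cover of $P$ gives a cover of $W$, so $\mu(W)\leq\mu(P)$.

The next lemma adjoins a pattern group whose orbits are entire fibers of $\rho$.

\begin{lemma}[Gluing]\label{Gluing}
Let $P_0$ be a submodule of $P$, and suppose that all $G$-orbits in $P\setminus P_0$ have the same size. Then $\mu(P)\leq\mu(P_0)+1$.
\end{lemma}
\begin{proof}
Let $H_0\subseteq\GL(V_0)$ and $\rho_0:V_0\rightarrow P_0$ be a cover with $\mu(P_0)$ orbit sizes, and let $Z=\ker(\rho_0)$. Choose a subspace $C$ with $P=P_0\oplus C$. Let
$$V=V_0\oplus C\qquad\text{and}\qquad \rho=\rho_0\oplus \mathrm{id}_C:V\rightarrow P,$$
so that $\ker(\rho)=Z$. Define
$$H=\{h\in\GL(V)\ \mid\ hV_0=V_0,\ h|_{V_0}\in H_0,\ \text{and $\rho h=g\rho$ for some $g\in G$}\}.$$

Suppose that $h_0\in H_0$ and $g\in G$ induce the same map on $P_0$. Extend $h_0$ to a linear map $h$ of $V$ by sending each vector $c$ in a basis of $C$ to a preimage of $gc$ under $\rho$. Then $\rho h=g\rho$. The map $h$ is invertible on $V_0$ and on $V/V_0\cong P/P_0$, so $h\in H$. By property (2) for $P_0$, every $h_0$ and every $g$ occurs in such a pair. Thus, $H$ induces $H_0$ on $V_0$, and $H$ induces the same group as $G$ on $P$.

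The elements of $H$ that act trivially on both $V_0$ and $P$ form the group $1+\fkn$, where
$$\fkn=\{X\in\End(V)\ \mid\ XV_0=0,\ XV\subseteq Z\}.$$
Hence $H$ is a $p$-group, and we have a cover of $P$. If $v\notin V_0$, then $(1+\fkn)v=v+Z$. It follows that
$$Hv=\rho^{-1}(G\rho(v))\qquad\text{and}\qquad |Hv|=|Z|\,|G\rho(v)|.$$
Since $\rho(v)\notin P_0$, this size does not depend on $v$. The remaining orbits of $H$ are the orbits of $H_0$ on $V_0$.
\end{proof}

\subsection{Polynomial functions on $U_n(\FF_p)$}

The group $G$ acts on functions $f:G\rightarrow\FF_p$ by $(gf)(x)=f(g^{-1}x)$. For $i<j$, give the matrix entry $x_{ij}$ the \emph{weight} $j-i$, and let weights add in monomials. Since
$$(g^{-1}x)_{ij}=x_{ij}+\sum_{i<l\leq j}(g^{-1})_{il}\,x_{lj},\qquad\text{where $x_{jj}=1$,}$$
the operator $g-1$ sends polynomials of weight at most $w$ to polynomials of weight at most $w-1$.

Fix $1\leq k\leq n/2$, so that $k<p$. Let $\cF$ be the space of functions $f$ such that
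\begin{enumerate}
\item[(1)] $f$ is given by a polynomial of weight less than $2k$,
\item[(2)] $(h-1)f$ is a constant function for every $h\in G_k$.
\end{enumerate}
Since $G_k$ is normal, $\cF$ is a module. It contains the constant function $\mathbf{1}$, and $G_{2k}$ acts trivially on it. The quotient $\overline{\cF}=\cF/\FF_p\mathbf{1}$ satisfies
\begin{equation}\label{FBar}
I^{2k}\overline{\cF}=0,\qquad\text{and}\qquad\text{$G_k$ acts trivially on $\overline{\cF}$.}
\end{equation}

\begin{lemma}\label{Divisible}
For each $g\in G\setminus G_{2k}$, there are $e\geq 1$ and $f\in\cF$ such that
$$(g-1)^e\in I^k\qquad\text{and}\qquad (g-1)^ef=\mathbf{1}.$$
\end{lemma}
\begin{proof}
Let $g\in G_a\setminus G_{a+1}$, so that $a<2k$, and choose $(i,j)$ with $j-i=a$ and $g_{ij}\neq 0$. Let $e=\lceil k/a\rceil$. By (\ref{DimensionSubgroup}), $(g-1)^e\in I^k$. It suffices to find $f\in\cF$ such that $(g-1)^ef$ is a nonzero constant.

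Suppose $a<k$, and let $f=x_{ij}^e$. This function has weight $ae<k+a<2k$ and is fixed by $G_k$, so $f\in\cF$. Since $g$ sends the function $x_{ij}$ to $x_{ij}-g_{ij}$, we have
$$(g-1)^ef=e!\,(-g_{ij})^e,$$
which is nonzero because $e\leq k<p$.

Suppose $k\leq a<2k$, so that $e=1$. Let $s(x)$ be the matrix obtained from $x$ by replacing with zero every entry of weight at least $k$. Then $xs(x)^{-1}\in G_k$, and $s(hx)=s(x)$ for $h\in G_k$. Let
$$f(x)=\bigl(xs(x)^{-1}\bigr)_{ij},$$
which is a polynomial of weight $a$. When two elements of $G_k$ are multiplied, their entries of weight less than $2k$ add. Thus,
$$f(hx)=f(x)+h_{ij}\qquad\text{for $h\in G_k$.}$$
It follows that $f\in\cF$ and $(g-1)f=-g_{ij}\neq 0$.
\end{proof}

The functions in the second case are a concrete version of the Magnus embedding \cite{Mag39} for the abelian normal subgroup $G_k/G_{2k}$ of $G/G_{2k}$.

\begin{proposition}\label{Peeling}
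Let $W$ be a module on which $G_{2k}$ acts trivially, and let $W'$ be a submodule containing $I^kW$. Then
$$\mu(W)\leq \mu\bigl(W'\oplus\Hom(\overline{\cF},W/W')\bigr)+1.$$
\end{proposition}
\begin{proof}
Consider the module
$$P=\{(w,\phi)\in W\oplus\Hom(\cF,W/W')\ \mid\ \phi(\mathbf{1})=w+W'\}$$
and its submodule
$$P_0=\{(w,\phi)\in P\ \mid\ \phi(\mathbf{1})=0\}\cong W'\oplus\Hom(\overline{\cF},W/W').$$
The group $G_{2k}$ acts trivially on $P$. Suppose that some $g\notin G_{2k}$ fixes $(w,\phi)\in P$. Then $\phi$ commutes with $g$. With $e$ and $f$ as in Lemma \ref{Divisible},
$$\phi(\mathbf{1})=\phi\bigl((g-1)^ef\bigr)=(g-1)^e\phi(f)\in I^k(W/W')=0,$$
so $(w,\phi)\in P_0$. Thus, every orbit in $P\setminus P_0$ has size $|G:G_{2k}|$. Since $P$ maps onto $W$, Lemma \ref{Gluing} gives $\mu(W)\leq\mu(P)\leq\mu(P_0)+1$.
\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem \ref{Sharpness}]
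Say that a module $W$ has \emph{level $k$} if $G_k$ acts trivially on $W$ and $I^{3k}W=0$. We show by induction on $t$ that
\begin{equation}\label{LevelBound}
\mu(W)\leq 5t+1\qquad\text{whenever $W$ has level $2^t$, for $0\leq t\leq d$.}
\end{equation}
If $t=0$, then $G$ acts trivially and $\mu(W)=1$.

Let $t\geq 1$ and $k=2^{t-1}$, and suppose that $W$ has level $2k$. Let $W_j=I^{jk}W$, so that $W_0=W$ and $W_6=0$. With $\overline{\cF}$ defined for this value of $k$, let
$$R_0=0\qquad\text{and}\qquad R_{j+1}=R_j\oplus\Hom(\overline{\cF},W_j/W_{j+1})\quad\text{for $0\leq j\leq 4$.}$$
Each $W_j/W_{j+1}$ is annihilated by $I^k$, so $G_k$ acts trivially on it by (\ref{DimensionSubgroup}). By (\ref{HomLength}) and (\ref{FBar}), every $R_j$ has level $k$. Apply Proposition \ref{Peeling} to the module $W_j\oplus R_j$ and its submodule $W_{j+1}\oplus R_j$ to obtain
$$\mu(W_j\oplus R_j)\leq\mu(W_{j+1}\oplus R_{j+1})+1\qquad\text{for $0\leq j\leq 4$.}$$
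Since $I^kW_5=0$, the module $W_5\oplus R_5$ has level $k$. By induction,
$$\mu(W)\leq \mu(W_5\oplus R_5)+5\leq 5t+1,$$
which proves (\ref{LevelBound}).

The natural module $\FF_p^n$ is faithful and has level $n=2^d$. It therefore has a cover $H\subseteq\GL(V)$ with at most $5d+1$ orbit sizes. The group $H$ maps onto $G$, so $\dl(H)\geq d$.
\end{proof}

Combining Theorem \ref{Sharpness} with Corollary \ref{LinearGroups} (a) determines the order of growth for orbit sizes.

\begin{corollary}
Let $D(m)$ be the largest derived length of a $p$-group that acts faithfully and linearly on a finite $\FF_p$-vector space with at most $m$ orbit sizes, where $p$ ranges over all primes. Then
$$\left\lfloor\frac{m-1}{5}\right\rfloor\leq D(m)\leq 2m-2.$$
\end{corollary}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item For class sizes we have not determined the order of growth. Centralizers in algebra groups are algebra groups, so the class sizes of $U_{2^d}(\FF_q)$ are powers of $q$, and there are fewer than $4^d$ of them. The best bound for $\dl(G)$ in terms of $m=|\cs(G)|$ therefore lies between a constant multiple of $\log m$ and $2m+O(\log m)$.
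\item The subgroup $V$ is a maximal abelian normal subgroup of $V\rtimes H$. Thus, Theorem \ref{Sharpness} shows that a sublinear bound for all $p$-groups, if there is one, cannot be obtained by counting only the class sizes that occur inside an arbitrary maximal abelian normal subgroup.
\end{enumerate}

\end{document}
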